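\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\cB}{\overline{B}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}

\begin{document}

\title{Unavoidable Points in Oka Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Oka property is preserved neither by deleting a point nor by blowing up
a point. For every $n\ge2$ we construct a discrete set $D\subset\C^n$ such
that $X=\C^n\setminus D$ is an Oka manifold, while for a dense set of points
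$p\in X$ neither $X\setminus\{p\}$ nor the blow-up of $X$ at $p$ is
dominable by $\C^n$. In particular, a non-tame discrete set may have an Oka
complement, and an unavoidable set in the sense of Rosay and Rudin may become
avoidable when one of its points is removed.
\end{abstract}

\subjclass{32Q56, 32H02, 32M17}
\keywords{Oka manifold, blow-up, unavoidable set, tame discrete set}

\maketitle

\section{Introduction}

Rosay and Rudin \cite{RR} discovered that infinite discrete subsets of
$\C^n$, $n\ge 2$, come in very different kinds. Some are \emph{tame}: an
automorphism carries them onto $\N\times\{0\}^{n-1}$. Others are
\emph{unavoidable}: they meet the image of every non-degenerate holomorphic
map $\C^n\to\C^n$. (Discrete sets are always assumed to be closed. A
holomorphic map between connected manifolds of the same dimension is
\emph{non-degenerate} if its Jacobian does not vanish identically.)

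This distinction is reflected in the following properties of the complement.

\begin{definition}
A connected complex manifold $X$ of dimension $n$ is \emph{dominable} if
there is a non-degenerate holomorphic map $\C^n\to X$. It is an \emph{Oka
manifold} if, for every $m$ and every compact convex set $K\subset\C^m$, each
holomorphic map from a neighbourhood of $K$ to $X$ is a uniform limit on $K$
of holomorphic maps $\C^m\to X$.
\end{definition}

Oka manifolds are dominable, as one sees by approximating a local
parametrization. We refer to \cite{Fo} for their theory.

In \cite{W} Winkelmann studied tame sets in complex linear algebraic groups
of dimension at least two without non-trivial characters, a class which
includes $\C^n$. He proved that deleting or blowing up a tame set yields an
Oka manifold, and that tameness is not affected by adding or removing
finitely many points.

Whether the Oka property itself tolerates such finite changes is one of the
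basic problems of Oka theory (see \cite{FL11,Fo13,FL14}):

\smallskip
{\em Let $X$ be an Oka manifold of dimension at least two and let $p\in X$.
Is $X\setminus\{p\}$ Oka? Is the blow-up of $X$ at $p$ Oka?}
\smallskip

An older problem of the same kind is among the questions of Rosay and Rudin
\cite{RR}. They asked whether an unavoidable discrete set is still
unavoidable after one of its points has been removed.

We show that all three questions have a negative answer, in every dimension
$n\ge2$.

We write $B(r)$ and $\cB(r)$ for the open and the closed ball of radius $r$
around $0\in\C^n$, and $JG$ for the complex Jacobian determinant of a map
$G$. The following notion allows us to treat deletion and blowing up together.

\begin{definition}
A holomorphic map $G$ from a domain in $\C^n$ to $\C^n$ \emph{hits} a set
$A\subset\C^n$ if there is a point $x$ with $G(x)\in A$ and $JG(x)\ne0$.
\end{definition}

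\section{Main results}

\subsection{Unavoidable points}

\begin{theorem}\label{main}
Let $n\ge2$ and let $P$ and $Q$ be disjoint countable subsets of $\C^n$.

Then there is a discrete set $D\subset\C^n$, disjoint from $P\cup Q$, with
the following properties.
\begin{enumerate}
\item
The domain $X=\C^n\setminus D$ is an Oka manifold, and so is $X\setminus A$
for every finite set $A\subset Q$.
\item
For every $p\in P$, every non-degenerate holomorphic map $G:\C^n\to\C^n$
hits $D\cup\{p\}$.
\end{enumerate}
In particular, the image of every non-degenerate holomorphic map $\C^n\to X$
contains $P$.
\end{theorem}

\begin{proof}
The set $D$ is constructed in \S\ref{sect-construction}. Assertion (i) is
Proposition~\ref{oka} and assertion (ii) is Corollary~\ref{unavoidable}.
\end{proof}

\subsection{Deleting and blowing up a point}

\begin{theorem}\label{point}
For every $n\ge2$ there are an Oka domain $X\subset\C^n$ and a dense set
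$P\subset X$ such that, for each $p\in P$, neither $X\setminus\{p\}$ nor the
blow-up of $X$ at $p$ is dominable. In particular, neither of them is Oka.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{main} with $P$ dense. The assertion about
$X\setminus\{p\}$ is immediate. Let $\pi:Y\to X$ be the blow-up at $p$ and
suppose that $h:\C^n\to Y$ is non-degenerate. The differential of $\pi$ is
singular along $\pi^{-1}(p)$. Hence $\pi\circ h$ is a non-degenerate map
which does not hit $D\cup\{p\}$, a contradiction.
\end{proof}

Thus, already for surfaces, the simplest bimeromorphic modification can
destroy both the Oka property and dominability. If $P$ and $Q$ are both
chosen dense, we also obtain the following.

\begin{corollary}
For every $n\ge 2$ there is an Oka domain $X\subset\C^n$ such that
\begin{enumerate}
\item
the set of all $x\in X$ for which $X\setminus\{x\}$ is Oka is dense and has
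dense complement;
\item
every dominable subdomain of $X$ is dense in $X$. In particular, the
complement of a closed ball in $X$ is never Oka.
\end{enumerate}
\end{corollary}

\subsection{Tame and unavoidable sets}

\begin{corollary}
Let $n\ge2$.
\begin{enumerate}
\item
There is an unavoidable discrete set in $\C^n$ which becomes avoidable when
one of its points is removed.
\item
There is an infinite discrete set in $\C^n$ which has an Oka complement but
is not tame. It even meets the image of every injective holomorphic map
$\C^n\to\C^n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $D$ be given by Theorem~\ref{main} with $P=\{0\}$. Then $D\cup\{0\}$ is
unavoidable, while $D$ is avoidable because its complement is Oka.

The set $D$ is infinite by Fact~\ref{finite} below. If it were tame, then
$D\cup\{0\}$ would be tame and would have an Oka complement \cite{W}.
Finally, suppose that $G:\C^n\to\C^n\setminus D$ is injective and
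holomorphic. After a translation we may assume $G^{-1}(0)\subset\{0\}$. Then
$G(e^{x_1},x_2,\dots,x_n)$ is non-degenerate and avoids $D\cup\{0\}$, which
is impossible.
\end{proof}

{\em History.} Deleting or blowing up finitely many points gives an Oka
manifold in the case of $\C^n$ (Gromov \cite{Gr}) and of complex tori of
dimension at least two (Forstneri\v c and L\'arusson \cite{FL14}, building
on Buzzard and Lu \cite{BL}). Kusakabe \cite{Ku24} proved that from a Stein
manifold with the density property one may delete any compact
holomorphically convex set. Recently An, Du, Guo, Wang and Xie
\cite[Theorem~7.6]{ADGWX} showed that finite sets may be deleted or blown up
in any product of two positive-dimensional Oka manifolds. By
Theorem~\ref{point}, the product hypothesis cannot be dropped.

The closest negative results concern infinite sets. Unavoidable discrete
sets exist in $\C^n$ \cite{RR} and in every Stein manifold \cite{W01}.
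Kusakabe \cite{Ku21} used the sets of Rosay and Rudin to obtain a non-Oka
blow-up of $\C^n$ along an infinite discrete set; see also Du \cite{Du}.
The Jacobian argument for the blow-up in the proof of Theorem~\ref{point} is
the one used in these papers.

\subsection{Idea of the proof}

Rosay and Rudin build an unavoidable set out of a sequence of finite
barriers. A bounded non-degenerate map which does not hit a barrier cannot
get past it, and a descending induction bounds the map. We use their scheme,
but we need to make a single point $p$ do the work of infinitely many barriers.

To this end we squeeze a large ball into a thin tube around a complex line,
and map the tube to a neighbourhood of an immersed curve with a point of high
multiplicity. This gives a local biholomorphism $F$ of the ball which sends
all points of a barrier to $p$. Since the tube is thin, holomorphic maps into
its image cannot jump between the branches of the curve, so they lift through
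$F$. If such a map avoids $p$, its lift avoids the whole barrier.

After composition with an automorphism, $F$ is close to the identity on a
smaller ball. Maps which are allowed to pass through $p$ can therefore use
the large ball for approximation. This gives the Oka property.

\section{Tools}

From now on $n\ge2$. Besides elementary function theory and the Oka--Weil
theorem we use two known results.

\begin{fact}[\cite{Gr}; see also {\cite[\S5.6]{Fo}}]\label{finite}
The complement of a finite subset of $\C^n$ is an Oka manifold.
\end{fact}

\begin{fact}[Anders\'en--Lempert \cite{AL}]\label{AL}
An injective holomorphic map $B(r)\to\C^n$ whose image is a Runge domain is a
locally uniform limit of automorphisms of $\C^n$.
\end{fact}

The next lemma collects two standard applications of shears.

\begin{lemma}\label{shears}
Let $\Sigma\subset\C^n$ be finite.
\begin{enumerate}
\item
For every $r>0$ there is a biholomorphic map
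$\theta=(z,w):\C^n\to\C\times\C^{n-1}$ such that $|z|<1$ on $\cB(r)$,
$|z|>2$ on $\Sigma\setminus\cB(r)$, $z$ is injective on $\Sigma$, and $w=0$
on $\Sigma$.
\item
Let $\phi_j:\Sigma\to\C^n$ be maps converging to the inclusion. For large $j$
there are automorphisms $\psi_j$ of $\C^n$ with
$\psi_j\circ\phi_j=\id_\Sigma$, such that $\psi_j\to\id$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $E=\Sigma\setminus\cB(r)$ and choose $r'>r$ with
$E\cap\cB(r')=\emptyset$. Given $e\in E$, choose a linear form $\ell$ which
is injective on $E$, is not proportional to $x_1$, and satisfies
$|\ell(e)|>\max_{\cB(r')}|\ell|$. Choose $v\in\ker\ell$ with $v_1\neq0$ and
consider the shear
\[
x\mapsto x+c\left(\frac{\ell(x)}{\ell(e)}\right)^{N}
\prod_{e'\in E\setminus\{e\}}\bigl(\ell(x)-\ell(e')\bigr)\cdot v .
\]
It fixes $E\setminus\{e\}$. For large $c$ it moves $e$ into
$\{|x_1|>2r'\}$. If $N$ is then chosen large, it is arbitrarily close to the
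identity on $\cB(r')$. Moving the points one after the other, we obtain an
automorphism which maps $\cB(r)$ into $B(r')$ and $E$ into $\{|x_1|>2r'\}$.
We divide it by $r'$. A small linear perturbation makes its first component
$z$ injective on $\Sigma$. Subtracting interpolation polynomials in $z$ from
the other components, we achieve $w=0$ on $\Sigma$.

(ii) Choose linear coordinates each of which is injective on $\Sigma$. For
$i=1,\dots,n$ in turn, correct the $i$-th coordinates of the points by a
shear $x_i\mapsto x_i+h(x_{i+1})$, where $x_{n+1}=x_1$ and $h$ is a Lagrange
polynomial. These polynomials tend to zero as $j\to\infty$.
\end{proof}

The following is a version of the barrier lemma of Rosay and Rudin
\cite[\S4]{RR}. We include their argument.

\begin{lemma}\label{barrier}
Let $K$ be a non-empty compact subset of an open set $U\subset\C^n$. Let
$Z\subset\C^n$ be countable, $M>0$ and $0<a<b$.

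Then there is a finite set $E\subset U\setminus(K\cup Z)$ with the following
property. If a holomorphic map $G:B(b)\to\cB(M)$ with $G(0)\in K$ and
$|JG(0)|\ge1$ does not hit $E$, then $G(\cB(a))\subset U$.
\end{lemma}

We call such a set $E$ a \emph{barrier for} $(K,U,M,a,b)$.

\begin{proof}
Let $E_1\subset E_2\subset\cdots$ be finite subsets of $U\setminus(K\cup Z)$
whose union is dense in $U\setminus K$. Suppose that for each $j$ some map
$G_j$ violates the assertion for $E_j$. By Montel's theorem we may assume
that $G_j\to G$ locally uniformly. Then $G(0)\in K$, $|JG(0)|\ge1$ and
$G(\cB(a))\not\subset U$. As $B(b)$ is connected, the open set
$G^{-1}(U\setminus K)$ is not empty. It contains a point near which $G$ is
biholomorphic. Therefore $G$ hits a point $e\in\bigcup_jE_j$. But then $G_j$
hits $e\in E_j$ for all large $j$, a contradiction.
\end{proof}

\section{Folding a ball along a curve}

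The key step is the following proposition. It identifies finitely many points
by a local biholomorphism which, for maps with a given base point, behaves
like a covering.

\begin{proposition}\label{fold}
Let $0<r<R$, $0<a<b$ and $\varepsilon>0$. Let $S\subset B(r)$ and
$E\subset B(R)\setminus\cB(r)$ be finite sets and let
$\lambda:E\to B(r)\setminus S$ be any map.

Then there is a holomorphic map $F:\C^n\to\C^n$ such that
\begin{enumerate}
\item
$JF$ has no zeros on $\cB(R)$;
\item
$|F(x)-x|<\varepsilon$ and $|JF(x)-1|<\varepsilon$ for all $x\in\cB(r)$;
\item
$F$ fixes $S\cup\lambda(E)$ pointwise and $F|_E=\lambda$;
\item
$F^{-1}(S)\cap\cB(R)=S$;
\item
for every holomorphic map $G:B(b)\to\C^n$ with image in $F(\cB(R))$ and
$G(0)\in S$ there is a holomorphic map $g:B(a)\to\cB(R)$ with $F\circ g=G$ on
$B(a)$ and $g(0)=G(0)$.
\end{enumerate}
\end{proposition}

We fix these data for the rest of the section. Put
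$\Sigma=S\cup E\cup\lambda(E)$, choose $\theta=(z,w)$ as in
Lemma~\ref{shears}(i), and write $t_x=z(x)$ for $x\in\Sigma$. Let
$\overline\Delta\subset\C$ be the closed unit disc.

\begin{lemma}\label{poly}
There is a polynomial $u$ in one variable such that
\begin{enumerate}
\item $u$ is injective on a neighbourhood of $\overline\Delta$;
\item $u(t_p)=t_p$ for $p\in\lambda(E)$ and $u(t_e)=t_{\lambda(e)}$ for
$e\in E$;
\item $u-t_p$ has only simple zeros for every $p\in\lambda(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|t_p|<1$ and $|t_e|>2$. By Runge's theorem with interpolation there
is a polynomial $u_0$ which satisfies (ii) and is as close to the identity on
$\{|t|\le2\}$ as we wish. Put $h(t)=\prod_{x\in E\cup\lambda(E)}(t-t_x)$ and
$u=u_0+ch$. Then (i) and (ii) hold for small $c$.

The zeros of $h$ are simple, so at each of them $u'$ vanishes for only one
value of $c$. If $u-t_p$ has a multiple zero elsewhere, then $-c$ is a
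critical value of the rational function $(u_0-t_p)/h$. Hence (iii) excludes
only finitely many $c$.
\end{proof}

We define
\[
\kappa(\tau)=\prod_{p\in\lambda(E)}(\tau-t_p),\qquad
v(t)=t\,\kappa(u(t)),\qquad
\gamma=(u,v,0,\dots,0):\C\to\C^n .
\]
The curve $\gamma$ is an immersion. Indeed, if $u'(t)=0$, then
$v'(t)=\kappa(u(t))$, which is non-zero by Lemma~\ref{poly}(iii). By
construction
\begin{equation}\label{nodes}
\gamma(t_e)=\gamma(t_{\lambda(e)})\qquad(e\in E).
\end{equation}
On the other hand,
\begin{equation}\label{recover}
t=\frac{v(t)}{\kappa(u(t))}\quad\text{and}\quad
\gamma^{-1}(\gamma(t))=\{t\}\qquad\text{if }\kappa(u(t))\ne0 .
\end{equation}
Since $u$ is injective on $\overline\Delta$ and $S\cap\lambda(E)=\emptyset$,
we have
\begin{equation}\label{simple}
\kappa(u(t_x))\neq0\qquad(x\in S).
\end{equation}

The polynomials $u'$ and $v'$ have no common zero, so there are polynomials
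$\alpha,\beta$ with $u'\beta-v'\alpha=1$. For
$(t,\omega)\in\C\times\C^{n-1}$ put
\[
T(t,\omega)=\bigl(u(t)+\omega_1\alpha(t),\ v(t)+\omega_1\beta(t),\
\omega_2,\dots,\omega_{n-1}\bigr).
\]
Then $T(t,0)=\gamma(t)$ and $JT(t,0)=1$. For $s>0$ we define
\[
\theta_s(x)=(z(x),s\,w(x)),\qquad I_s=T\circ\theta_s .
\]
Each $\theta_s$ is an automorphism of $\C^n$. We have $I_s\to\gamma\circ z$
uniformly on $\cB(R)$ as $s\to0$, and $I_s(x)=\gamma(t_x)$ for all
$x\in\Sigma$ and all $s$.

\begin{lemma}\label{lift}
For all sufficiently small $s>0$ the following holds.
\begin{enumerate}
\item
$JI_s$ has no zeros on $\cB(R)$.
\item
If $x\in S$, $y\in\cB(R)$ and $I_s(y)=I_s(x)$, then $y=x$.
\item
Let $x\in S$ and let $G:B(b)\to\C^n$ be holomorphic with image in
$I_s(\cB(R))$ and $G(0)=I_s(x)$. Then there is a holomorphic map
$g:B(a)\to\cB(R)$ with $I_s\circ g=G$ on $B(a)$ and $g(0)=x$.
\end{enumerate}
\end{lemma}

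\begin{proof}
Let $C=z(\cB(R))$. By compactness there are $\rho,\rho'>0$ such that, for
every $t\in C$, the map $T$ is biholomorphic on the ball $N_t$ of radius
$\rho$ around $(t,0)$, and $T(N_t)$ contains the ball of radius $\rho'$
around $\gamma(t)$. This implies (i).

For (ii), let $s_j\to0$ and let $y_j\in\cB(R)$ satisfy
$I_{s_j}(y_j)=\gamma(t_x)$. By \eqref{recover} and \eqref{simple} we have
$z(y_j)\to t_x$. So $\theta_{s_j}(y_j)\in N_{t_x}$ for large $j$. As $T$ is
injective there, $\theta_{s_j}(y_j)=(t_x,0)$, that is, $y_j=x$.

Suppose that (iii) fails. Then there are numbers $s_j\to0$ and corresponding
maps $G_j$ which do not lift. We may assume that they belong to the same
point $x\in S$. The maps $G_j$ are uniformly bounded, so we may also assume
that they converge locally uniformly to a map $G=(G^1,\dots,G^n)$. This map
has values in $\gamma(C)$, and $G(0)=\gamma(t_x)$.

\emph{Step 1: the limit lifts through $\gamma$.}
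Let $H=\{y\in B(b):\kappa(G^1(y))=0\}$. By \eqref{simple} we have
$0\notin H$, so $H$ is a nowhere dense analytic set. By \eqref{recover}, the
holomorphic function $\zeta=G^2/(\kappa\circ G^1)$ on $B(b)\setminus H$ has
values in $C$ and satisfies $G=\gamma\circ\zeta$. Being bounded, it extends
holomorphically to $B(b)$ with the same properties. Moreover $\zeta(0)=t_x$.

\emph{Step 2: the maps $G_j$ lift through $I_{s_j}$.}
Fix $a'$ with $a<a'<b$. For large $j$ and $y\in B(a')$ let $h_j(y)$ be the
unique point of $N_{\zeta(y)}$ with $T(h_j(y))=G_j(y)$. Then
$h_j\to(\zeta,0)$ uniformly on $B(a')$. Locally, $h_j$ is the composition of
$G_j$ with one branch of $T^{-1}$, so it is holomorphic. Also
$h_j(0)=(t_x,0)$. Thus
\[
g_j=\theta_{s_j}^{-1}\circ h_j:B(a')\to\C^n
\]
satisfies $I_{s_j}\circ g_j=G_j$ and $g_j(0)=x$. It remains to show that
$|g_j|\le R$ on $B(a)$ for large $j$.

\emph{Step 3: the bound away from $H$.}
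Let $L\subset B(a')\setminus H$ be compact. We claim that
$g_j(L)\subset\cB(R)$ for large $j$. Otherwise, along a subsequence, there
are points $y_j\in L$ with $g_j(y_j)\notin\cB(R)$. Choose $x_j\in\cB(R)$ with
$I_{s_j}(x_j)=G_j(y_j)$. We may assume that $y_j\to y\in L$ and
$z(x_j)\to t$. Then $\gamma(t)=\gamma(\zeta(y))$. Since $y\notin H$,
\eqref{recover} gives $t=\zeta(y)$. Hence
$\theta_{s_j}(x_j)\in N_{\zeta(y_j)}$ for large $j$. By the definition of
$h_j$ this means $\theta_{s_j}(x_j)=h_j(y_j)$. So $g_j(y_j)=x_j\in\cB(R)$, a
contradiction.

\emph{Step 4: the bound near $H$.}
Every point of $\cB(a)$ is the centre of a closed affine complex disc in
$B(a')$ whose boundary circle does not meet $H$: it suffices to take a small
disc in a line which is not contained in $H$. Small translates of this disc
have the same property. By compactness of $\cB(a)$, the discs can be chosen
such that all boundary circles lie in one compact set
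$L\subset B(a')\setminus H$. Step~3 and the maximum principle now give
$|g_j|\le R$ on $\cB(a)$ for large $j$. This contradicts the choice of $G_j$.
\end{proof}

\begin{lemma}\label{runge}
There is $r'>r$ such that, for all sufficiently small $s>0$, the map $I_s$
sends $B(r')$ biholomorphically onto a Runge domain.
\end{lemma}

\begin{proof}
Choose $r'>r$ with $|z|<1$ on $\cB(r')$. The map $T$ is injective on
$\overline\Delta\times\{0\}$ and locally biholomorphic there. Hence it is
biholomorphic on a neighbourhood $V$ of this set.

The set $\gamma(\overline\Delta)$ is the graph, over the closed Jordan domain
$u(\overline\Delta)$, of a map which is holomorphic in a neighbourhood of
that domain. By Runge's theorem it is polynomially convex. Thus it has a
compact polynomially convex neighbourhood $W\subset T(V)$. For small $s$ we
have $\theta_s(B(r'))\subset V$ and $I_s(B(r'))\subset W$. Then $I_s$ is
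injective on $B(r')$. Its inverse is the restriction of
$\theta_s^{-1}\circ(T|_V)^{-1}$, which is a uniform limit of polynomial maps
on $W$ by the Oka--Weil theorem. Since polynomials are dense in the space of
holomorphic functions on $B(r')$, the same follows for $I_s(B(r'))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fold}]
Fix $s$ so small that Lemmas~\ref{lift} and~\ref{runge} apply. By
Fact~\ref{AL} there are automorphisms $\Psi_j$ converging to $I_s$ locally
uniformly on $B(r')$. Then $\Psi_j^{-1}\circ I_s\to\id$ locally uniformly on
$B(r')$. We correct these maps on the finite set $S\cup\lambda(E)$ by
Lemma~\ref{shears}(ii). For large $j$ this yields an automorphism $\Phi$
such that
\[
F=\Phi\circ I_s
\]
satisfies (ii) and fixes $S\cup\lambda(E)$ pointwise. By \eqref{nodes} we
have $F(e)=F(\lambda(e))=\lambda(e)$ for $e\in E$, which completes (iii).
Finally, (i), (iv) and (v) follow from the three parts of Lemma~\ref{lift},
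the last one being applied to $\Phi^{-1}\circ G$.
\end{proof}

\section{Construction of the discrete set}\label{sect-construction}

Enlarging $P$ and $Q$ only strengthens Theorem~\ref{main}. So we may assume
that $P=\{p_1,p_2,\dots\}$ and $Q=\{q_1,q_2,\dots\}$ are infinite and that
$Q$ is dense. We fix real numbers
\[
1<a_1<b_1<c_1<a_2<b_2<c_2<\dots<2 .
\]

An \emph{approximation problem} is a tuple $(m,L,f,A,N)$, where $m$ and $N$
are positive integers, $L\subset\C^m$ is the convex hull of a non-empty
finite subset of $\Q[i]^m$, $f:\C^m\to\C^n$ is a polynomial map with
coefficients in $\Q[i]$, and $A\subset Q$ is finite. There are countably many
approximation problems, and we fix an enumeration of them.

We construct recursively radii $r_k$ and finite sets
$D_k\subset B(r_k)\setminus(P\cup Q)$ such that $p_i,q_i\in B(r_k)$ for
$i\le k$. We start with $D_1=\emptyset$ and any $r_1>\max\{1,|p_1|,|q_1|\}$.
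Given $r_k$ and $D_k$, stage $k$ consists of the following choices, made in
this order.

\smallskip
\emph{(a) The radius $R_k$.}
Consider those among the first $k$ approximation problems $(m,L,f,A,N)$ for
which $f(L)\cap(D_k\cup A)=\emptyset$. For each of them Fact~\ref{finite}
provides a holomorphic map
\begin{equation}\label{solution}
f_k:\C^m\to\C^n\setminus(D_k\cup A)\quad\text{with}\quad
|f_k-f|<1/N\ \text{ on }L.
\end{equation}
Choose $R_k>r_k+1$ so large that each of these finitely many maps satisfies
\begin{equation}\label{room}
|f_k(y)|<R_k\quad\text{for }|y|\le N.
\end{equation}

\smallskip
\emph{(b) Barriers to be folded.}
By Lemma~\ref{barrier} there are pairwise disjoint barriers
$E_{k,1},\dots,E_{k,k}$ for
\[
\bigl(\cB(r_k),\ B(r_k+1),\ R_k+1,\ a_k,\ b_k\bigr).
\]
These sets are not added to $D$.

\smallskip
\emph{(c) The map $F_k$.}
We apply Proposition~\ref{fold} with $r=r_k$, $R=R_k+1$, $a=b_k$, $b=c_k$,
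$\varepsilon=2^{-k}$ and
\[
S=D_k\cup\{q_1,\dots,q_k\},\qquad E=E_{k,1}\cup\dots\cup E_{k,k},\qquad
\lambda\equiv p_i\ \text{ on }E_{k,i}.
\]
Let $F_k$ be the resulting map. Put
\[
K_k=F_k(\cB(R_k)),\qquad U_k=F_k(B(R_k+1)).
\]
Then $U_k$ is a bounded open neighbourhood of the compact set $K_k$.

\smallskip
\emph{(d) The radius $r_{k+1}$.}
Choose $r_{k+1}>r_k+1$ such that $B(r_{k+1}-1)$ contains $U_k$, $p_{k+1}$ and
$q_{k+1}$.

\smallskip
\emph{(e) New points of $D$.}
Choose a barrier $C_k\subset U_k\setminus(K_k\cup P\cup Q)$ for
\[
\bigl(K_k,\ U_k,\ r_{k+1}+1,\ c_k,\ a_{k+1}\bigr)
\]
and put $D_{k+1}=D_k\cup C_k$.

\smallskip
This completes the recursion. We define $D=\bigcup_kD_k$. This set is
disjoint from $P\cup Q$.

\begin{lemma}\label{avoid}
The set $D$ is discrete. If $A\subset\{q_1,\dots,q_k\}$, then $F_k$ maps
$\cB(R_k)\setminus(D_k\cup A)$ into $\C^n\setminus(D\cup A)$.
\end{lemma}

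\begin{proof}
We have $|F_k-\id|<1$ on $\cB(r_k)$. For $y\in B(r_k-1)$, Brouwer's fixed
point theorem therefore applies to $x\mapsto x-F_k(x)+y$ on $\cB(r_k)$, and
shows that $y\in K_k$. Hence
\[
B(r_k-1)\subset K_k\subset U_k\subset B(r_{k+1}-1).
\]
For $l\ge k$ the set $C_l$ is disjoint from $K_l\supset K_k$. On the other
hand $D_k\subset K_k$, because $F_k$ fixes $D_k$. Thus $D\cap K_k=D_k$, and
$D$ is discrete.

Now let $x\in\cB(R_k)$ and $F_k(x)\in D\cup A$. Since $F_k(x)\in K_k$, we get
$F_k(x)\in D_k\cup A$. Parts (iv) and (iii) of Proposition~\ref{fold} give
$x=F_k(x)\in D_k\cup A$.
\end{proof}

\section{The Oka property}

\begin{proposition}\label{oka}
Let $A\subset Q$ be finite, possibly empty.

Then $Y=\C^n\setminus(D\cup A)$ is an Oka manifold.
\end{proposition}

\begin{proof}
Let $L\subset\C^m$ be compact and convex and let $f$ be a holomorphic map
from a neighbourhood of $L$ to $Y$. We first show that $f$ can be
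approximated uniformly on $L$ by holomorphic maps to $Y$ which are defined on
arbitrarily large balls.

We may enlarge $L$ slightly to a polytope with vertices in $\Q[i]^m$. As $Y$
is open, the Oka--Weil theorem allows us to assume that $f$ is a polynomial
map with coefficients in $\Q[i]$ and $f(L)\subset Y$. Let $N$ be an integer
with $L\subset\{|y|<N\}$. The problem $(m,L,f,A,N)$ is treated at every
sufficiently late stage $k$. Choose $k$ so large that in addition
$A\subset\{q_1,\dots,q_k\}$ and $f(L)\subset B(r_k-1)$. By \eqref{solution},
\eqref{room} and Lemma~\ref{avoid}, the map $F_k\circ f_k$ sends
$\{|y|\le N\}$ into $Y$. Since $f_k(L)\subset B(r_k)$, we have
\[
|F_k\circ f_k-f|<2^{-k}+1/N\quad\text{on }L .
\]
As $N$ and $k$ may be taken arbitrarily large, this proves the claim.

Now let $L=L_0\subset L_1\subset\cdots$, where $L_1,L_2,\dots$ are closed
balls whose interiors exhaust $\C^m$. Starting with $h_0=f$, the claim
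yields holomorphic maps $h_j$ from neighbourhoods of $L_j$ to $Y$ such that
\[
\max_{L_j}|h_{j+1}-h_j|\le2^{-j-2}\min\{\varepsilon,d_0,\dots,d_j\}.
\]
Here $\varepsilon>0$ is given and $d_i>0$ is the distance from $h_i(L_i)$ to
$D\cup A$. The sequence converges to an entire map $h$. We have
$|h-h_i|\le d_i/2$ on $L_i$ for every $i$, so $h(\C^m)\subset Y$. Moreover
$|h-f|<\varepsilon$ on $L$.
\end{proof}

\section{Unavoidability}

We prove an estimate of Landau type.

\begin{proposition}\label{landau}
Let $i,j\le l$ and let $G:B(2)\to\C^n$ be a bounded holomorphic map with
$G(0)=q_j$ which does not hit $D\cup\{p_i\}$.

Then $|JG(0)|\le3(r_l+1)^n$.
\end{proposition}

\begin{proof}
For $k\ge l$ let $\G_k$ be the family of all holomorphic maps
$h:B(a_k)\to B(r_k+1)$ with $h(0)=q_j$ which do not hit $D_k\cup\{p_i\}$. Put
\[
M_k=\sup\bigl(\{1\}\cup\{|Jh(0)|:h\in\G_k\}\bigr).
\]
We claim that
\begin{equation}\label{descent}
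M_{k+1}\le(1+2^{-k})M_k .
\end{equation}

Let $h\in\G_{k+1}$. We may assume that $|Jh(0)|\ge1+2^{-k}$. We have
$h(0)=q_j=F_k(q_j)\in K_k$, and $h$ does not hit the barrier $C_k$. Therefore
$h(B(c_k))\subset U_k$. By Proposition~\ref{fold}(v) there is a holomorphic
map
\[
g:B(b_k)\to\cB(R_k+1)\quad\text{with}\quad F_k\circ g=h,\quad g(0)=q_j .
\]
The map $F_k$ is locally biholomorphic on $\cB(R_k+1)$ and sends
$D_k\cup\{p_i\}\cup E_{k,i}$ into $D_k\cup\{p_i\}$. Since $h$ does not hit
the latter set, $g$ does not hit the former. Furthermore
\[
|Jg(0)|=\frac{|Jh(0)|}{|JF_k(q_j)|}\ge\frac{|Jh(0)|}{1+2^{-k}}\ge1 .
\]
Now the barrier $E_{k,i}$ forces $g(B(a_k))\subset B(r_k+1)$. So the
restriction of $g$ to $B(a_k)$ belongs to $\G_k$, and \eqref{descent}
follows.

Cauchy's estimate gives $M_l\le(r_l+1)^n$. Since
$\prod_{k\ge1}(1+2^{-k})<3$, we get $M_k\le3(r_l+1)^n$ for all $k\ge l$.
Finally, $G$ is bounded, so its restriction to $B(a_k)$ belongs to $\G_k$ for
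large $k$.
\end{proof}

\begin{corollary}\label{unavoidable}
Let $p\in P$. Then every non-degenerate holomorphic map $G:\C^n\to\C^n$ hits
$D\cup\{p\}$.
\end{corollary}

\begin{proof}
Suppose that $G$ does not hit $D\cup\{p\}$. As $Q$ is dense, $G$ hits $Q$.
After a translation in the source we may assume that $G(0)\in Q$ and
$JG(0)\ne0$. Proposition~\ref{landau} applies to the maps $x\mapsto G(tx)$ on
$B(2)$ and bounds $t^n|JG(0)|$ independently of $t>0$. This is absurd.
\end{proof}

\section{Stein and compact manifolds}

Our Oka manifolds are complements of discrete sets, so they are neither Stein
nor compact. Theorem~\ref{main} does not decide whether deleting or blowing
up a point preserves the Oka property when the original manifold is Stein or
compact.

The construction also leaves a dense set of points whose deletion does no
harm. We do not know whether there is an Oka manifold $X$ of dimension
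$n\ge2$ for which every non-degenerate holomorphic map $\C^n\to X$ is
surjective, as is the case for elliptic curves in dimension one.

\end{document}
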